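# Reed–Solomon codes beat the Johnson bound with constant list size, on every evaluation set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every rate $R\in(0,1)$ there are constants $\delta>0$ and $L$ such that every Reed–Solomon code of rate $R$ over every prime field is $(1-\sqrt R+\delta,\,L)$-list-decodable. The best previous list-size bound beyond the Johnson radius, for arbitrary evaluation points, was linear in the block length. The result also holds in constant characteristic $p$: for $R\ne1/4$ it suffices that $p>1/(\sqrt R-R)$, and for $R>1/4$ it suffices that $p\nmid\lceil 1/(1-\sqrt R)\rceil$. For infinitely many intervals of rates it holds over every field. This answers negatively a question of Alrabiah, Goyal and Guruswami on whether the Johnson radius is tight for Reed–Solomon codes at every rate.

## 1. Introduction

A Reed–Solomon (RS) code of rate $R$ consists of the evaluations of the polynomials of degree less than $Rn$ on a set $S$ of $n$ field elements. It is $(r,L)$-list-decodable if every Hamming ball of relative radius $r$ contains at most $L$ codewords. The Johnson bound gives constant $L$ at every radius below $1-\sqrt R$. Capacity is $1-R$.

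### Previous results

**Chosen evaluation sets.** Randomly punctured RS codes beat the Johnson bound. Ferber, Kwan and Sauermann [FKS] obtained radius $1-\varepsilon$ at rate $\Omega(\varepsilon)$, and asked whether an explicit RS code can beat the Johnson bound at all. Random RS codes are now known to reach capacity with constant list size [BGM, GZ, AG]. There are also deterministic constructions of special evaluation sets; see [Det] and the companion paper announced in [AGG].

**Arbitrary evaluation sets.** Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ] and Jeronimo [Jer] proved that RS codes have list size $n^{O(1)}$ up to capacity, provided the characteristic exceeds the dimension (see [HKS]). Just beyond the Johnson radius, the best bound is $O(n)$, again in large characteristic; see the account of Gabizon's work in [HKS, §3.3.1] and the work surveyed in [AC]. To our knowledge, two things were unknown beyond the Johnson radius for arbitrary evaluation sets:

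- any bound independent of $n$ over prime fields;
- any polynomial bound in constant characteristic.

**Limitations.** Let $q$ be a prime power, and let $R=q^{-2}$ or $R=(1-1/q)^2$. Alrabiah, Goyal and Guruswami [AGG] found RS codes of rate $R$ over extensions of $\mathbb F_q$ with $n^{\Omega(\log n)}$ codewords in a ball of radius $1-\sqrt R+o(1)$. See [Zhu] for related results over binary fields. They left open whether this happens at every rate. They also showed that over prime fields the list size can be unbounded at a constant gap from capacity.

### The new result

**Theorem 1.** Fix $R\in(0,1)$ and put $N=\lceil 1/(1-\sqrt R)\rceil$. There are $\delta>0$ and $L<\infty$, depending only on $R$, with the following property. Let $\mathbb F$ be a field of characteristic $p\ge0$, let $S\subseteq\mathbb F$ have size $n$, and let $(y_\alpha)\in\mathbb F^S$. Assume at least one of the following:

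- **(a)** $p=0$ or $p\ge n$;
- **(b)** $R\neq1/4$ and $p>1/(\sqrt R-R)$;
- **(c)** $R>1/4$ and $p\nmid N$;
- **(d)** $N\ge4$ and $1-\sqrt R>(N+1)/N^2$.

Then at most $L$ polynomials $f$ of degree at most $(R+\delta)n$ satisfy $f(\alpha)=y_\alpha$ for at least $(\sqrt R-\delta)n$ points $\alpha\in S$.

In particular, every RS code in the following families is $(1-\sqrt R+\delta,L)$-list-decodable.

| Fields | Rates | Case |
|---|---|---|
| all prime fields | all $R\in(0,1)$ | (a) |
| all fields of characteristic $\ne2$ | $R=1/2$ | (c) |
| all binary fields | $1/4<R<121/256$ | (c), (d) |
| all fields | $R\in(\frac49,\frac{121}{256})\cup(\frac9{16},\frac{361}{625})\cup\cdots$ | (d) |

The last row answers the question of [AGG]. Their examples also show that arithmetic conditions of this kind are necessary:

- At $R=p^{-2}$ the conclusion fails in characteristic $p$, and $1/(\sqrt R-R)\le p+2$. So the threshold in (b) cannot be lowered by more than 2.
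- At $R=(1-1/q)^2$ we have $N=q$. So for $q\ge3$, condition (c) covers every characteristic except the one in which the conclusion is false.

The constant $\delta$ is small, and we do not compute it. The theorem is combinatorial and gives no new decoding algorithm.

### Method

A very large list at the Johnson radius is nearly extremal for the Johnson bound. A determinant then forces all its members to solve one equation $y'=P(x,y)/Q(x,y)$ of bounded degree in $y$. After we blow up the points $(\alpha,y_\alpha)$, the graphs of the list members become almost disjoint invariant curves of a vector field. Intersection theory then forces the polar curve of this field to be inseparable. There is one numerical exception, at $R=1/4$, which we treat separately.

Lemma 3 uses the first-order "hidden derivative" identity of [BCPZZ]. Studying curves through a foliation tangent to them is an idea of Bogomolov [Bog], and facts (F1)–(F3) below are standard [Bru]. We use basic intersection theory on surfaces [Har, Chapter V and Appendix A], which holds in every characteristic.

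## 2. An extremal sequence

Put $a=\sqrt R$ and $b=1-a$, and suppose the theorem fails for $R$. Then for each integer $\nu$ there is an instance with $\delta=1/\nu$ and $\nu$ distinct polynomials in the list. We may take $\mathbb F$ algebraically closed, and assume that the same one of (a)–(d) holds for all $\nu$.

All asymptotics are as $\nu\to\infty$, and implied constants depend only on $R$. Put $k=\lfloor(R+1/\nu)n\rfloor$. For large $\nu$ a list member is determined by its agreement set, so $\nu\le2^n$ and $n\to\infty$.

**Lemma 2.** After deleting $o(n)$ points of $S$, there are distinct list members $f_1,\dots,f_M$, with $M\to\infty$, whose agreement sets $A_i$ satisfy
$$k=a^2n+o(n),\qquad \sum_i\big||A_i|-an\big|+\sum_{i<i'}\big|k-|A_i\cap A_{i'}|\big|=o(n).\tag{1}$$
Moreover, let $\pi_\alpha$ be the fraction of indices $i$ with $\alpha\in A_i$. Then for a constant $c>0$,
$$c\le\pi_\alpha\le1-c\ \text{ for all }\alpha,\qquad\sum_\alpha|\pi_\alpha-a|=o(n).\tag{2}$$

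*Proof.* Let $\rho_\alpha$ be the fraction of all $\nu$ polynomials that agree with $y$ at $\alpha$. Distinct polynomials agree on at most $k$ points. So $\sum\rho_\alpha\ge an-o(n)$ and $\sum\rho_\alpha^2\le k+n/\nu$. Expanding the square gives $\sum(\rho_\alpha-a)^2=o(n)$.

Sample $f_1,\dots,f_M$ independently and uniformly from the list. The size $|A_i|$ is always at least $an-o(n)$ and has mean $an+o(n)$. The size $|A_i\cap A_{i'}|$ is at most $k$ unless $f_i=f_{i'}$, and has mean $k+o(n)$. So each summand in (1) has expectation $o(n)$.

Let $c=\min(a,b)/2$, and call $\alpha$ bad if $\pi_\alpha\notin[c,1-c]$. By Hoeffding's inequality, the expected number of bad points is at most $(2e^{-c^2M/2}+o(1))n$.

Let $M\to\infty$ slowly enough. By Markov's inequality, some sample consists of distinct polynomials, satisfies (1), and has $o(n/M^2)$ bad points. Deleting the bad points preserves (1).

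Finally, $\sum\pi_\alpha=an+o(n)$ and $\sum\pi_\alpha^2\le k+n/M$. Hence $\sum(\pi_\alpha-a)^2=o(n)$, which gives (2). ∎

## 3. A differential equation for the list

**Lemma 3.** Let $m\ge2$, and let $g_1,\dots,g_{2m}\in\mathbb F[x]$ have degree at most $k$. Let $\mathcal D$ be the determinant whose row for $g=g_i$ is
$$(1,g,\dots,g^{m-1},\ g',g'g,\dots,g'g^{m-1}).$$
Then $\deg\mathcal D\le m^2k$. If $s$ of the $g_i$ take a common value at $\alpha$, then $\mathcal D$ vanishes at $\alpha$ to order at least $(s^2-5)/4$.

*Proof.* The degree bounds of the columns sum to $m^2k$.

Subtracting one constant from all the $g_i$ is a unitriangular column operation. So we may assume that $\alpha=0$ and that the common value is $0$. For $1\le l<m$, replace the column $g^l$ by
$$g^l-x\,g'g^{l-1}=g^{l-1}(g-xg').$$
If $g(0)=0$, then $x^2$ divides $g-xg'$. So on the $s$ special rows the columns vanish to orders at least
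$$0,\,0,\,1,\,2,\,2,\,3,\,3,\,\dots,\,m$$
in some order. The $l$-th term of this sequence is $\lfloor l/2\rfloor$, except that the second term is $0$. The first $s$ terms therefore sum to at least $\lfloor s^2/4\rfloor-1\ge(s^2-5)/4$. Now expand $\mathcal D$ along the special rows. ∎

Fix an integer $m>5/(2ab)$. Take any $2m$ of the $f_i$, and let $s_\alpha$ count those that agree with $y$ at $\alpha$. By (1), uniformly in this choice,
$$\sum_\alpha\frac{s_\alpha^2-5}{4}=\frac{2ma+2m(2m-1)a^2-5}{4}\,n+o(n)=m^2k+\frac{2mab-5}{4}\,n+o(n).$$
This exceeds $m^2k$, so all these determinants vanish identically.

The corresponding $M\times2m$ matrix therefore has dependent columns over $\mathbb F(x)$. So there are $P,Q\in\mathbb F[x,y]$, not both zero and of $y$-degree less than $m$, with
$$Q(x,f_i)\,f_i'=P(x,f_i)\quad\text{for all }i.\tag{3}$$
Here $Q\ne0$, since otherwise $P$ would have $M$ roots.

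Divide $P$ and $Q$ by their gcd, and discard the fewer than $m$ polynomials $f_i$ that are roots of the gcd. This preserves (1)–(3), after halving $c$. Now $P$ and $Q$ are coprime, so $Q(x,f_i)\neq0$ for all $i$.

## 4. The surface and its vector field

### 4.1. Setup

Let $X_0$ be the Hirzebruch surface with charts $(x,y)$ and $(1/x,\,y/x^k)$, where the second coordinate ranges over $\mathbb P^1$. Let $\Phi$ be the class of a fibre of $x$. Let $\sigma$ be the class of the graph of a polynomial of degree at most $k$. Then $\sigma^2=k$, $\sigma\cdot\Phi=1$ and $\Phi^2=0$. The section $B=\{y=\infty\}$ has class $\sigma-k\Phi$.

Let $X$ be the blow-up of $X_0$ at the $n$ points $(\alpha,y_\alpha)$, with exceptional curves $E_\alpha$. Its canonical class and second Chern number are
$$K=-2\sigma+(k-2)\Phi+\sum_\alpha E_\alpha,\qquad c_2(X)=n+4.$$
The fibre over $\alpha\in S$ has two components, $E_\alpha$ and $E_\alpha'$, which meet in one *node*. At the node, $x-\alpha$ is a product of two local coordinates, so $dx$ vanishes there.

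The graph of $f_i$ becomes a smooth rational curve $C_i$ of class $\sigma-\sum_{\alpha\in A_i}E_\alpha$. By (1),
$$\sum_{i<i'}C_i\cdot C_{i'}=o(n).\tag{4}$$
Put $H=\frac1M\sum_iC_i$. Its class is $\sigma-\sum_\alpha\pi_\alpha E_\alpha$.

Consider the rational vector field $\partial=\partial_x+(P/Q)\partial_y$. There is a unique divisor $D$ such that $\partial$ is a section of $T_X\otimes\mathcal O(D)$ with finite zero scheme $Z$. Multiplying $\partial$ by a local equation of $D$ gives a regular local vector field $v$ with isolated zeros. We write $|Z|$ for the length of $Z$.

Let $\Gamma$ be an irreducible curve with local equation $g$. The restrictions $v(g)|_\Gamma$ form a section of $\mathcal O(D+\Gamma)|_\Gamma$. We call $\Gamma$ *invariant* if this section is zero. We use three facts.

- **(F1)** $|Z|=c_2(T_X\otimes\mathcal O(D))=D^2-D\cdot K+n+4$.
- **(F2)** If $\Gamma$ is not invariant, then $(D+\Gamma)\cdot\Gamma\ge0$, because the section above is nonzero.
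- **(F3)** If $\Gamma$ is invariant, smooth and rational, then $|Z\cap\Gamma|=D\cdot\Gamma+2$. Indeed, $\partial$ restricts to a nonzero section of $T_\Gamma\otimes\mathcal O(D)$ with zero scheme $Z\cap\Gamma$.

Let $T$ be the effective divisor with local equation $v(x)$, or $v(1/x)$ near $x=\infty$. Its class is $D+2\Phi$. In the affine plane, away from the blown-up points, it is given by $Q=0$. It passes through every node, since $dx$ vanishes there.

By (3), each $C_i$ is invariant and is not a component of $T$. By (F3), $T\cdot C_i=|Z\cap C_i|$.

Write $T=W+V$, where $V$ consists of the components contained in fibres. The *degree* of a curve is its intersection number with $\Phi$. The degree $\kappa$ of $W$ counts the poles of $(P/Q)\partial_y$ on the generic fibre, so $\kappa<m$.

Call a component $\Gamma$ of $W$ *separable* if $x:\Gamma\to\mathbb P^1$ is separable. An inseparable component exists only if $p>0$, and its degree is a multiple of $p$. Also,
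$$\text{a separable component of }W\text{ is not invariant.}\tag{5}$$
Indeed, at a general point of such a component, $dx$ is nonzero on the tangent line, whereas $v\neq0$ and $v(x)=0$.

### 4.2. The graphs almost avoid the polar curve

Let $\|V\|$ be the sum of the multiplicities in $V$.

**Lemma 4.** We have $T\cdot H=o(n)$, $\|V\|=o(n)$, and $|Z|\le W^2-W\cdot K+n+o(n)$.

*Proof.* Put $h=T\cdot H\ge0$. The cokernel of $\mathcal O_X\to\bigoplus_i\mathcal O_{C_i}$ has length $\sum_{i<i'}C_i\cdot C_{i'}$. Tensoring with $\mathcal O_Z$ and using (4) gives
$$Mh=\sum_i|Z\cap C_i|\le|Z|+o(n).$$

By (2), every irreducible curve in a fibre has intersection number at least $c$ with $H$. Since $W\cdot H\ge0$, we get $\|V\|\le h/c$. We also have $V^2\le0$, $W\cdot V\le\kappa\|V\|$ and $|K\cdot V|\le2\|V\|$. So (F1) gives
$$|Z|\le W^2-W\cdot K+n+O(h+1).$$

Write the class of $W$ as $\kappa\sigma+e\Phi-\sum j(\alpha)E_\alpha$, where $0\le j(\alpha)\le\kappa$. From $0\le W\cdot H\le h$ we get $e=O(n+h)$. Hence $W^2-W\cdot K=O(n+h)$.

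Altogether $Mh=O(n+h)$. Since $M\to\infty$, we get $h=o(n)$, and all three claims follow. ∎

### 4.3. Limiting inequalities

Let $\Gamma$ be either $B$ or an effective subdivisor of $W$. Write its class as $d_\Gamma\sigma+e_\Gamma\Phi-\sum_\alpha j_\Gamma(\alpha)E_\alpha$. Then $j_\Gamma(\alpha)=\Gamma\cdot E_\alpha$ is an integer between $0$ and $d_\Gamma$. Since $\Gamma\cdot H=o(n)$, (2) gives
$$e_\Gamma=a\sum_\alpha j_\Gamma(\alpha)-d_\Gamma k+o(n).\tag{6}$$

Since $\kappa<m$, we can pass to a subsequence along which the following data are constant:

- the number of components of $W$, with their degrees, multiplicities and separability;
- whether $B$ is invariant, and which component of $W$, if any, equals $B$.

We may also assume that the joint distribution of the $j_\Gamma(\alpha)$, for uniform $\alpha\in S$, converges. We regard the limits $j_\Gamma$ as integer-valued random variables, and set
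$$u_\Gamma=j_\Gamma-a\,d_\Gamma,\qquad j=j_W,\qquad u=u_W.$$
Note that $u_B=-a$. Substituting (6) and $k=a^2n+o(n)$ into the intersection form gives
$$\frac{\Gamma\cdot\Gamma'}{n}\to-\mathbb E[u_\Gamma u_{\Gamma'}],\qquad\frac{K\cdot\Gamma}{n}\to d_\Gamma\,ab+(b-a)\,\mathbb Eu_\Gamma.\tag{7}$$

For all but $o(n)$ points $\alpha$, the divisor $V$ has no component over $\alpha$. For these $\alpha$, the curve $W$ passes through the node, so it meets both $E_\alpha$ and $E'_\alpha$. Hence
$$1\le j\le\kappa-1.\tag{8}$$

Lemma 4 and (7) give
$$0\le\limsup\frac{|Z|}{n}\le\zeta:=1-\mathbb Eu^2-\kappa ab-(b-a)\,\mathbb Eu.\tag{9}$$

Finally, $D\cdot\Gamma=W\cdot\Gamma+o(n)$. So (F2) gives
$$\mathbb E[u\,u_\Gamma]+\mathbb Eu_\Gamma^2\le0\quad\text{if }\Gamma\text{ is irreducible and not invariant.}\tag{10}$$

**Lemma 5.** We have $\kappa ab\le1$. If $a>1/2$, then $B$ is invariant and
$$\mathbb Eu\ge0,\qquad\mathbb Eu^2+b\,\mathbb Ej\le1.\tag{11}$$

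*Proof.* Suppose $B$ is invariant. By (F3), $0\le D\cdot B+2\le|Z|$, so $0\le a\,\mathbb Eu\le\zeta$. Since $\mathbb Ej=\kappa a+\mathbb Eu$, this is exactly (11). It implies $\kappa ab\le1$.

Suppose $B$ is not invariant. Then (10) gives $\mathbb Eu\ge a$, so $\mathbb Eu^2\ge a\,\mathbb Eu$. Now $\zeta\ge0$ gives
$$1\ge\kappa ab+b\,\mathbb Eu\ge(\kappa+1)ab.$$
By (8), $\kappa-1\ge\mathbb Ej\ge(\kappa+1)a$, which says $(\kappa+1)b\ge2$. Together these force $a\le1/2$. ∎

## 5. Proof of Theorem 1 for $R\ne1/4$

**Lemma 6.** Suppose every component of $W$ is separable. Then $a=1/2$, $\kappa=4$ and $j=2$. Moreover, $W$ is reduced and does not contain $B$.

*Proof.* By (5), inequality (10) holds for each component $\Gamma$. Multiply it by the multiplicity $m_\Gamma$ of $\Gamma$ in $W$, and sum:
$$\mathbb Eu^2+\sum_\Gamma m_\Gamma\,\mathbb Eu_\Gamma^2\le0.$$
So every $u_\Gamma$ is zero. In particular, $B$ is not a component, and $j=\kappa a$ is a constant integer.

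Let $W_0$ be the reduced curve underlying $W$, with degree $\kappa_0\le\kappa$ and local equation $g$. The forms $dg\wedge dx$ define a section of $\mathcal O(K+W_0+2\Phi)|_{W_0}$. By separability, this section is nonzero on each component. It vanishes at each of the $n-o(n)$ nodes on $W_0$. Therefore
$$(K+W_0+2\Phi)\cdot W_0\ge n-o(n).$$

By (7), this says $\kappa_0ab\ge1$. Lemma 5 then gives $\kappa_0=\kappa$ and $\kappa ab=1$. Thus $j(\kappa-j)=\kappa$, that is, $(j-1)(\kappa-j-1)=1$. By (8), $j=2$ and $\kappa=4$. ∎

For the rest of this section $a\ne1/2$, so $W$ has an inseparable component.

**Cases (a) and (b).** The inseparable component gives
$$0<p\le\kappa\le\frac1{ab}=\frac1{\sqrt R-R}.$$
This contradicts (b). Since $n\to\infty$, it also contradicts (a).

In cases (c) and (d) we have $a>1/2$. Put
$$\ell=\kappa-j\ge1,\qquad\beta=\kappa b,\qquad\tau=\mathbb E\ell-1.$$
Then $u=\beta-\ell$. Lemma 5 gives $0\le\tau\le\beta-1$ and $\beta\le1/a<2$. In particular, $b\ge1/\kappa$ and $\kappa\ge3$.

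**Lemma 7.** If $a>1/2$, then $\kappa=N$. If moreover $\kappa\ge4$, then $b\le(\kappa+1)/\kappa^2$.

*Proof.* Since $\ell-1$ is a nonnegative integer, $\operatorname{Var}\ell\ge\tau-\tau^2$. Substituting this into (11) gives
$$\beta^2-\beta-b+\tau(3-2\beta-b)\le0.$$
The left side is linear in $\tau$, so the inequality holds at $\tau=0$ or at $\tau=\beta-1$.

At $\tau=0$ it says $\beta\le1+1/\kappa$. At $\tau=\beta-1$ it says $\psi(\beta)\le0$, where
$$\psi(z)=(z-1)(3-z)-z^2/\kappa.$$
The function $\psi$ is concave. For $\kappa\ge4$ we have
$$\psi(1+1/\kappa)=\kappa^{-1}(1-3/\kappa-1/\kappa^2)>0,\qquad\psi(2)=1-4/\kappa\ge0.$$
Since $\beta<2$, we again get $\beta\le1+1/\kappa$. This proves the second claim.

It follows that $1/\kappa\le b<1/(\kappa-1)$ when $\kappa\ge4$. The same holds when $\kappa=3$, because $b<1/2$. Hence $\kappa=\lceil1/b\rceil=N$. ∎

**Case (d).** Lemma 7 contradicts (d).

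**Case (c).** We show that every component of $W$ is inseparable. Then $p$ divides $\kappa=N$, which contradicts (c).

Suppose $\Gamma$ is a separable component, of degree $d$. Since $W$ also has an inseparable component, $d\le\kappa-2$. By (5) and Lemma 5, $\Gamma\ne B$. So $\Gamma\cdot B\ge0$, and (7) gives $\mathbb Eu_\Gamma\ge0$.

Put $\ell_\Gamma=d-j_\Gamma\ge0$ and $\lambda=\mathbb E\ell_\Gamma$. Then $u_\Gamma=db-\ell_\Gamma$ and $\lambda\le db$. Inequality (10) reads
$$\operatorname{Cov}(\ell,\ell_\Gamma)+\mathbb Eu\,\mathbb Eu_\Gamma+\operatorname{Var}\ell_\Gamma+(db-\lambda)^2\le0.$$

The first term equals $\mathbb E[(\ell-1)\ell_\Gamma]-\tau\lambda$, so it is at least $-\tau\lambda$. The second term is nonnegative. The third is at least $\lambda-\lambda^2$. Hence
$$\lambda(1-\lambda-\tau)+(db-\lambda)^2\le0.$$
But $\lambda+\tau\le(d+\kappa)b-1\le2(\kappa-1)b-1<1$. So both terms vanish, and $db=\lambda=0$. This is a contradiction.

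## 6. Proof of Theorem 1 for $R=1/4$

Only (a) can apply here, so $p=0$ or $p\ge n$. All components of $W$ are then separable, and Lemma 6 applies.

In this section, "almost all" means all but $o(n)$. The *height* of a rational function is its degree as a map $\mathbb P^1\to\mathbb P^1$. A function is *small* if its height is $o(n)$.

**Step 1: the equation of $W$.** By (6), $e:=e_W=W\cdot B$ is $o(n)$, and it is nonnegative. The image of $W$ in $X_0$ is defined by a squarefree quartic $\sum_{s=0}^4c_s(x)y^s$, with $c_4\ne0$ and $\deg c_s\le(4-s)k+e$.

Put $k'=k+e=n/4+o(n)$, and change variables to $Y=4c_4y+c_3$. Let $Y_i=4c_4f_i+c_3$, which has degree at most $k'$. Let $(\alpha,Y_\alpha)$ be the image of $(\alpha,y_\alpha)$. After multiplication by $256c_4^3$, the quartic becomes
$$\Psi=Y^4-6\Delta Y^2+q_1Y+q_0.$$
Here $\Delta,q_1,q_0\in\mathbb F[x]$ have degrees at most $2k',3k',4k'$, and $\Psi$ is squarefree over $\mathbb F(x)$.

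For almost all $\alpha$, the curve $\Psi=0$ has multiplicity 2 at $(\alpha,Y_\alpha)$. It also has a vertical tangent there, because $W$ passes through the node. So $\Psi_{YY}$ vanishes at that point, and hence so does $G:=Y^2-\Delta$. It follows that
$$G^2-\Psi=4\Delta Y^2-q_1Y+(\Delta^2-q_0)$$
has multiplicity at least 2 at almost all the points $(\alpha,Y_\alpha)$.

The discriminant of this quadratic thus has double zeros at almost all $\alpha$. Its degree is at most $6k'=3n/2+o(n)$, so it is zero.

If $\Delta=0$, then $q_1=0$, and $q_0$ has too many double zeros to be nonzero. This would give $\Psi=Y^4$, which is not squarefree. So $\Delta\neq0$, and Gauss's lemma gives
$$G^2-\Psi=\varepsilon\,(rY-t)^2,\qquad\varepsilon,r,t\in\mathbb F[x],\quad\gcd(r,t)=1,\quad\varepsilon r^2=4\Delta.$$
Here $\deg r\le k'$ and $\deg t\le2k'$.

Let $\eta=t^2-\Delta r^2$. It is nonzero, since otherwise $t/r$ would be a double root of $\Psi$. Also $\deg\eta\le4k'-\deg\varepsilon$.

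At almost every $\alpha$, either $\varepsilon$ has a multiple zero, or $rY-t$ vanishes at $(\alpha,Y_\alpha)$. In the second case $\eta(\alpha)=0$. Therefore
$$n-o(n)\le\tfrac12\deg\varepsilon+\deg\eta\le4k'-\tfrac12\deg\varepsilon.$$
So $\varepsilon$ is small and $\deg\eta=n+o(n)$. Since $\eta=t^2-\varepsilon r^4/4$, we conclude:

- $G$ and $rY-t$ both vanish at almost all the points $(\alpha,Y_\alpha)$;
- $\theta:=t/r^2$ has height $n/2+o(n)$.

**Step 2: conjugate solutions.** For all but at most three indices $i$, the polynomials $G(x,Y_i)$ and $rY_i-t$ are nonzero. Both have degree at most $n/2+o(n)$, and both vanish on almost all of $A_i$. So the functions
$$w_i=\frac{G(x,Y_i)}{rY_i-t},\qquad\mu_i=\frac{w_i^2+\varepsilon}{4w_i}$$
are small.

The map $Y_i\mapsto\mu_i$ is at most four-to-one. At least half of the indices satisfy $T\cdot C_i\le2\,T\cdot H=o(n)$. Choose three such indices, say $1,2,3$, with $\mu_1,\mu_2,\mu_3$ distinct. Fix $i\in\{1,2,3\}$.

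The quadratic $Y^2-\Delta-w_i(rY-t)$ has roots $Y_i$ and $Y_i^*=w_ir-Y_i$. At almost every $\alpha$, the value $Y_\alpha$ is a root of its specialization. So $Y_i^*(\alpha)=Y_\alpha$ for almost all $\alpha\notin A_i$.

Put $f^*=(Y_i^*-c_3)/(4c_4)$. Its numerator has degree at most $k+o(n)$, and its denominator has degree $o(n)$. Its agreement set $A^*$ contains almost all of $S\setminus A_i$, so $|A^*|\ge n/2-o(n)$.

The graph of $f^*$ is a smooth rational curve $C^*\subset X$ of class $\sigma+e^*\Phi-\sum_{\alpha\in A^*}E_\alpha$, with $e^*=o(n)$. Hence
$$D\cdot C^*=n-2|A^*|+o(n),\qquad(C^*)^2=n/4-|A^*|+o(n).$$
The sum of these is negative, so $C^*$ is invariant by (F2). By (5), it is not a component of $T$. Thus $f^*$ solves $y'=P/Q$.

Moreover, (F3) gives $|A^*|\le n/2+o(n)$. So $|A^*\cap A_i|=o(n)$, and in particular $f^*\ne f_i$.

**Step 3: few distinct zeros.** Let $x_0\in\mathbb F$ be a zero of $g=f_i-f^*$. Suppose $Q(x_0,f_i(x_0))\ne0$. Since $f_i$ and $f^*$ both solve $y'=P/Q$, the function $g'/g$ is regular at $x_0$. So the order of $g$ at $x_0$ is zero in $\mathbb F$. This is impossible, because that order lies between $1$ and $n/4+o(n)$.

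Hence either $x_0\in A_i\cap A^*$, or $C_i$ meets $T$ above $x_0$. So $g$ has $o(n)$ distinct zeros.

The discriminant of the quadratic in Step 2 is
$$(4c_4g)^2=(Y_i-Y_i^*)^2=(w_i^2+\varepsilon)r^2-4w_it=4w_ir^2(\mu_i-\theta).$$
So $\theta-\mu_i$ has $o(n)$ distinct zeros, for each $i\in\{1,2,3\}$.

**Step 4: contradiction.** Consider the cross-ratio
$$\varphi=\frac{(\theta-\mu_1)(\mu_2-\mu_3)}{(\theta-\mu_3)(\mu_2-\mu_1)}.$$
It is obtained from $\theta$ by an invertible Möbius transformation with small coefficients, so its height is $n/2+o(n)$. It is therefore nonconstant, and it is separable because $p=0$ or $p\ge n$.

Outside $o(n)$ points of $\mathbb P^1$, the $\mu_i$ take three distinct finite values, and $\theta$ takes none of them. So $\varphi^{-1}\{0,1,\infty\}$ has $o(n)$ points. By the Riemann–Hurwitz formula, this set has at least $\deg\varphi+2$ points. This contradiction completes the proof of Theorem 1. ∎

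## 7. What remains open

Over prime fields, the largest radius at which every RS code has bounded list size lies strictly above the Johnson radius, by Theorem 1. At the rates treated in [AGG], such as $R=1/3$, it lies strictly below capacity. Its exact value is unknown.

Theorem 1 does not decide every pair $(R,p)$. It leaves open, for example, rate $1/2$ in characteristic 2, and rate $1/4$ in odd characteristic $p<n$.
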